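\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{stmaryrd}
\usepackage{hyperref}
\title{Ax--Schanuel for Drinfeld modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 \textit{Mathematics Subject Classification}. Primary 11G09, 11J93; Secondary 13N15, 14L15, 14G22.}
\thanks{\textit{Key words and phrases}. Hasse--Schmidt derivations, Frobenius kernels, Drinfeld modules, unlikely intersections.}

\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\spf}{Spf}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Dd}{\mathbb{D}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Oo}{\mathcal{O}}
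\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\ww}{\mathfrak{w}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\begin{abstract}
We prove the Ax--Schanuel theorem, with and without derivatives, for products of Drinfeld modular varieties of arbitrary ranks, over arbitrary coefficient rings and in every positive characteristic. We deduce the geometric part of the Zilber--Pink conjecture for these varieties.
\end{abstract}
\maketitle

\section{Introduction}
\noindent
This paper concerns the algebraic relations between the coordinates of a Drinfeld period domain and the modular functions on it. Let $\pi:\Omega\to Y$ be the uniformization of a product of Drinfeld modular varieties of ranks $r_1,\ldots,r_n$, and let $U$ be an irreducible analytic subvariety of $\Omega$ which lies in no proper weakly special subvariety. We show (Theorem \ref{main}) that
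$$\td_U(z,\pi)\geqslant \dim U+\sum_i(r_i-1),\qquad \td_U(z,\pi,D\pi,D^2\pi)\geqslant \dim U+\sum_i(r_i^2-1).$$
Here $\td_U$ is the transcendence degree of the listed functions restricted to $U$, and $D\pi,D^2\pi$ are the Hasse--Schmidt derivatives of orders one and two. There is no restriction on the ranks, the coefficient rings or the characteristic.

In characteristic $0$, such inequalities go back to Ax \cite{Ax1}. They were proved for the $j$-function by Pila and Tsimerman \cite{PT} and for Shimura varieties by Mok, Pila and Tsimerman \cite{MPT}. Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN} gave a differential proof. In positive characteristic, Kowalski \cite{Ko} treated a class of formal maps into commutative algebraic groups. The closest result to ours is due to Binyamini, Novikov and Saettone \cite{BNS2}, who extended their Ax--Lindemann theorem \cite{BNS1} to the second inequality above for powers of the Drinfeld modular curve, that is for rank $2$ and the ring $\Ff_q[T]$, with $q$ odd. They leave the case of even $q$ open. As far as we know, not even the Ax--Lindemann theorem was available in rank at least $3$.

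Our method comes from the work of Hoffmann and Kowalski \cite{HK} on the model theory of Hasse--Schmidt derivations (\emph{HS-derivations} for short). They regard an iterative HS-derivation as a direct system of actions of Frobenius kernels. Each of these actions is then studied by linear algebra over its field of constants, by comparing the tensor square of the field with a truncated polynomial ring \cite[Sections 3.2 and 3.4]{HK}. We apply this to period matrices. At each level we get a cocycle with values in a Frobenius kernel, and the tensor square is free over the image of this cocycle simply because it comes from a field extension. In the limit, the freeness becomes flatness and gives the dimension count.

The overall plan is that of \cite{Ax2}, \cite{BCFN} and \cite{BNS2}: an atypical intersection produces a proper formal subgroup, which is contained in a proper algebraic subgroup, and this makes the monodromy small. From \cite{BNS2} we also take the use of Goursat's lemma and the Tate conjecture to turn small monodromy into an isogeny. Three further things are needed in our generality. We replace the Ramanujan system of rank $2$ (see \cite{BoP}) by a recursion for quasi-periods. We handle the formal subgroups of $\PGL_r$ also when $p$ divides $r$. Finally, we have to deal with duality for $r\geqslant 3$, and with Frobenius twists between different coefficient rings. The main arithmetic input is the monodromy theorem of Breuer and Pink \cite{BP}.

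Section \ref{secdef} fixes the notation. In Section \ref{sectow}, we prove an inequality for abstract HS-fields. In Section \ref{secas}, we apply it to periods and obtain the Ax--Schanuel and Ax--Lindemann theorems. In Section \ref{seczp}, we prove the geometric part of the Zilber--Pink conjecture, and the whole conjecture for those curves in a Drinfeld modular variety which are not defined over the algebraic closure of the global field. Section \ref{secfur} lists what our method does not reach.

\subsection{Quasi-periods and Frobenius kernels}
We explain here, for the ring $\Ff_q[t]$, where the HS-structure comes from. Let $\phi_t=t+g_1\tau+\ldots+g_r\tau^r$ be a Drinfeld module which varies analytically, with the exponential $\exp$ and a period $\omega$. For $k\geqslant 1$, consider the quasi-period
$$P_k(\omega)=\sum_{\nu\geqslant 0}t^{\nu}\exp(\omega/t^{\nu+1})^{q^k}.$$
It is the $q^k$-th power of an analytic function, and the functional equation of $\exp$ gives
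$$(t-t^{q^k})P_k=g_1^{q^k}P_{k+1}+\ldots+g_r^{q^k}P_{k+r}.$$
Let $h_m$ be the matrix of the values of $P_m,\ldots,P_{m+r-1}$ on a basis of the lattice. Then $h_m$ is constant for the $m$-truncated HS-derivatives, while $h_{m+1}h_m^{-1}$ consists of $q^m$-th powers of \emph{algebraic} functions on the moduli space. These two properties replace a differential equation for $h_1$, which we never write down.

\section{Definitions, notation and conventions}\label{secdef}
\noindent
Let $C$ be the completion of an algebraic closure of $\Ff_p((1/\theta))$. Varieties, group schemes and rigid spaces are taken over $C$, and points are $C$-points unless another ring is named. If $g$ is a matrix or a point of a projective space, then $g^{(p^m)}$ is obtained by raising its entries to the power $p^m$.

A \emph{global field} is a finite extension $F$ of $\Ff_p(\theta)$ inside $C$. The absolute value of $C$ gives a place $\infty$ of $F$. We write $F_\infty$ for the completion, $A$ for the ring of elements which are integral away from $\infty$, $\Ff_q$ for the field of constants and $\Aa$ for the ring of ad\`eles away from $\infty$. Every pair consisting of a global function field of characteristic $p$ and a place arises in this way. The following data are fixed.
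\begin{itemize}
\item Global fields $F_1,\ldots,F_n$, with the rings $A_i$ and $\Aa_i$, and integers $r_1,\ldots,r_n\geqslant 2$.
\item The variety $\Pp=\prod_i\Pp^{r_i-1}$, whose points are tuples $z=(z_1,\ldots,z_n)$ of row vectors.
\item The group $G=\prod_iG_i$, where $G_i=\PGL_{r_i}$. It acts on $\Pp$ from the right.
\item An isomorphism $\widehat{\Oo}_{G,1}\cong C\llbracket \mathbf{w}\rrbracket$. The ideal generated by $\mathbf{w}$ is denoted by $\ww$.
\end{itemize}

\subsection{Truncations and isogenies}
We follow the terminology of \cite{HK}. An \emph{$e$-dimensional HS-derivation} on a field $L\supseteq C$ is a $C$-algebra map $\Dd:L\to L\llbracket X_1,\ldots,X_e\rrbracket$ which is the identity modulo $\mathbf{X}$. Its reduction modulo $(X_1^{p^m},\ldots,X_e^{p^m})$ is denoted by $\Dd[m]$. The elements fixed by $\Dd$ (resp. $\Dd[m]$) are its \emph{absolute constants}. Those of $\Dd[m]$ form a field containing $L^{p^m}$.

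We write $G[m]$ for the kernel of the $m$-th power of the Frobenius morphism, and $\widehat{G}$ for the formal group of $G$. Formal subgroups $\Bb\subseteq\widehat{G}$ and subgroup schemes $N\subseteq G$ are closed, but they need not be reduced. We put $\Bb[m]=\Bb\cap G[m]$. The following is a consequence of Chevalley's isogeny theorem, see \cite[Section 9.6]{Sp}.

\begin{fact}\label{isog}
If two connected semisimple groups are related by an isogeny and all the simple factors of one of them have type $A$, then their root systems are isomorphic. An isogeny from $G$ onto an adjoint group is a product of powers of the Frobenius morphisms of the $G_i$, followed by an isomorphism. Each automorphism of $\PGL_r$ has the form $g\mapsto ug^{\dagger}u^{-1}$, where $g^\dagger=g$, or $r\geqslant 3$ and $g^\dagger$ is the inverse transpose of $g$.
\end{fact}

\subsection{Drinfeld modular varieties}\label{secdmv}
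Our references are \cite{Dr} and \cite{Hu}. The period domain $\Omega^r_F$ is the complement in $\Pp^{r-1}$ of the $F_\infty$-rational hyperplanes. Take an $A$-lattice $\Lambda$ in the space $F^r$ of column vectors, and a non-zero ideal $\mathfrak{l}$ of $A$ with at least two prime divisors. The automorphisms of $\Lambda$ which are trivial on $\mathfrak{l}^{-1}\Lambda/\Lambda$ form a subgroup $\Gamma\subset\SL_r(F)$ acting freely on $\Omega^r_F$. The quotient $Y$ is a smooth affine variety, namely a component of a fine moduli space, and the quotient map $\pi$ is \'etale.

We trivialize the line bundle of the universal Drinfeld module by a non-zero torsion section. This gives $\phi:A\to\Oo(Y)\{\tau\}$ and an $F$-linear map $\omega:F^r\to\Oo(\Omega^r_F)$ with the following properties. The lattice of $\phi$ at $\pi(z)$ is $\omega(\Lambda)(z)$. If $\lambda_1,\ldots,\lambda_r$ is the standard basis of $F^r$, then the $\omega(\lambda_j)$ are homogeneous coordinates of $z$. For $\gamma\in\Gamma$, we have $\omega(\lambda)(z\gamma)=\omega(\gamma\lambda)(z)$.

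We make these choices for each pair $(F_i,r_i)$, and get $\Omega_i,\Gamma_i,Y_i,\phi_i$. From now on
$$\Omega=\prod_i\Omega_i,\qquad \Gamma=\prod_i\Gamma_i,\qquad Y=\prod_iY_i,\qquad \pi:\Omega\to Y.$$
An \emph{analytic subvariety} of $\Omega$ is a reduced irreducible closed analytic subspace $U$ of an admissible open subset. We use the basic properties of irreducible rigid spaces from \cite{Co}. In particular, $\Oo(U)$ embeds into the completed local ring at any smooth point, and proper closed analytic subsets of $U$ are nowhere dense. By Baire's theorem applied to a polydisc, countably many such subsets do not cover $U$.

\subsection{Special subvarieties}\label{secspecial}
\begin{definition}\label{defelem}
An \emph{elementary subvariety} of $\Omega$ is a non-empty set given by one of the following conditions.
\begin{enumerate}
\item[(a)] The point $z_i$ is equal to a given point of $\Omega_i$.
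\item[(b)] $z_i\gamma=cz_i$ as vectors, where $\gamma\in M_{r_i}(F_i)$ is not scalar and $c\in C$.
\item[(c)] $z_j=z_i^{(p^m)}\gamma$, where $i\neq j$, $m\geqslant 0$, $F_j=F_i^{p^m}$, $r_i=r_j$ and $\gamma\in\GL_{r_j}(F_j)$.
\end{enumerate}
An analytic subvariety is \emph{free} if no elementary subvariety contains it.
\end{definition}
\noindent
There are countably many elementary subvarieties of types (b) and (c). Each elementary subvariety is the image of an embedding $\iota:\Omega'\to\Omega$, where $\Omega'$ is a product of period domains of smaller dimension. For (a) and (c), we omit the $i$-th and the $j$-th factor respectively. For (b), we replace $\Omega_i$ by $\Omega^{r'}_{F'}$, where $F'=F_i(c)$ and $r'=r_i/[F':F_i]$, and we omit this factor if $r'=1$. The map $\iota$ extends to a closed embedding $\Pp'\to\Pp$. For a suitable level on $\Omega'$, it induces a finite morphism $Y'\to Y$, which is built from the inclusion morphisms and Hecke correspondences of \cite{Hu} and from Frobenius morphisms.

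The images of the compositions of such embeddings (including $\Omega$ itself) are called \emph{weakly special}. They are \emph{special} if type (a) is not used. We use the same names for their images in $Y$, which are closed subvarieties. Thus $U$ is free if and only if it lies in no proper weakly special subvariety. For $n=1$, we recover the special subvarieties of \cite{Br} and \cite{Hu}, which are defined over $F^{\mathrm{alg}}$.

\begin{remark}\label{degree}
The Zariski closures in $\Pp$ of the special subvarieties have bounded degree. Indeed, at most $\dim Y$ embeddings are composed, and all the fields which occur have bounded degree over $\Ff_p(\theta)$. The embeddings of type (b) are linear. For type (c) we have $\theta^{1/p^m}\in F_i$, which bounds $m$.
\end{remark}

\section{Frobenius towers and HS-derivations}\label{sectow}
\noindent
In this section, $C$ may be any algebraically closed field of characteristic $p$. Let $E$ be a finitely generated extension of $C$, of transcendence degree $d$.

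\begin{definition}
A \emph{tower} over $E$ is a sequence $(h_m)_{m\geqslant 1}$ in $G(E)$ such that $h_{m+1}h_m^{-1}\in G(E^{p^m})$ for each $m$. It is \emph{dense} if there is no subgroup scheme $N\neq G$ such that $h_mN\in(G/N)(E^{p^m})$ for all $m$.
\end{definition}
\noindent
Towers are a matrix form of the Frobenius-divided bundles of \cite{Gi} and \cite{MvdP}.

\subsection{The cocycle of a tower}
We fix a tower. Let $E_m$ be the field generated over $E^{p^m}$ by the coordinates of $h_m$, so $E_{m+1}\subseteq E_m$. We put
$$R_m=E\otimes_{E^{p^m}}E,\qquad R=\varprojlim R_m,$$
and we regard these as $E$-algebras via the first factor. Choosing a separating transcendence basis of $E$, we see that $R=E\llbracket y_1,\ldots,y_d\rrbracket$ and $R_m=R/(y_1^{p^m},\ldots,y_d^{p^m})$. Consider
$$\kappa_m=(h_m\otimes 1)^{-1}(1\otimes h_m)\in G[m](R_m).$$
The tower condition says that $\kappa_{m+1}$ reduces to $\kappa_m$. Hence we get a local $E$-algebra map $E\llbracket\mathbf{w}\rrbracket\to R$. We denote its kernel by $I$, its image by $B$ and the maximal ideal of $B$ by $\nn$. Let $I_m$ and $B_m$ be the kernel and the image of $E\llbracket\mathbf{w}\rrbracket\to R_m$.

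The ideals $I_m$ decrease and their intersection is $I$. By Chevalley's lemma \cite[Ch. VIII, Thm. 13]{ZS}, for each $k$ we have
\begin{equation}\label{chev}
I_m+\ww^k=I+\ww^k\qquad\text{for all large } m.
\end{equation}
Since $h_m\otimes 1$ is an $E$-point, the $E$-algebra $B_m$ is generated by the coordinates of $1\otimes h_m$. Therefore
\begin{equation}\label{free}
B_m=E\otimes_{E^{p^m}}E_m,\qquad R_m=B_m\otimes_{E_m}E.
\end{equation}

\begin{lemma}\label{flat}
The ring $R$ is flat over $B$, and $d=\dim B+\dim R/\nn R$.
\end{lemma}
\begin{proof}
Fix $k$. For large $m$, the ring $B/\nn^k$ is a quotient of $B_m$ by \eqref{chev}, and $R_m$ is free over $B_m$ by \eqref{free}. Hence $R_m/\nn^kR_m$ is free over $B/\nn^k$. The module $R/\nn^kR$ is the inverse limit of these modules. The transition maps are onto, so they split, and $R/\nn^kR$ is a direct product of projective $B/\nn^k$-modules. Since $B/\nn^k$ is Noetherian, this product is flat. The local criterion \cite[Thm. 22.3]{Mat} shows that $R$ is flat over $B$, and the equality follows from \cite[Thm. 15.1]{Mat}.
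\end{proof}

\begin{lemma}\label{subgroup}
Assume that $\bigcap_mE_m=C$. Then there is a formal subgroup $\Bb\subseteq\widehat{G}$, defined over $C$, whose base change to $E$ is $\spf B$.
\end{lemma}
\begin{proof}
The point $\kappa_m$ has coordinates in $E_m\otimes_{E^{p^m}}E_m$. By \eqref{free}, the base change of this $E_m$-algebra to $E$ is $B_m$. Hence the subspace $(I_m+\ww^k)/\ww^k$ of $E[\mathbf{w}]/\ww^k$ is defined over $E_m$. By \eqref{chev}, the reduced echelon basis of $(I+\ww^k)/\ww^k$ has its entries in $E_m$ for all large $m$, so in $C$. This holds for each $k$, thus $I=JE\llbracket\mathbf{w}\rrbracket$ for an ideal $J$ of $C\llbracket\mathbf{w}\rrbracket$. Let $\Bb=\spf(C\llbracket\mathbf{w}\rrbracket/J)$.

The ring $R_m\otimes_ER_m$ is the tensor cube of $E$ over $E^{p^m}$. Let $\kappa^{12},\kappa^{13},\kappa^{23}$ be the images of $\kappa_m$ under the three natural maps from $R_m$ to this ring. Then
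$$\kappa^{23}=(\kappa^{12})^{-1}\kappa^{13}.$$
Take $f\in J$. We have $f(\kappa_m)=0$, and the coefficients of $f$ are in $C$, so $f(\kappa^{23})=0$. This says that the power series $f(u^{-1}v)$ on $\widehat{G}\times\widehat{G}$ vanishes in the subring $B_m\otimes_EB_m$ of $R_m\otimes_ER_m$. By \eqref{chev}, it vanishes in $B/\nn^k\otimes_EB/\nn^k$ for each $k$, so it vanishes on $\Bb\times\Bb$. Therefore $\Bb$ is a subgroup.
\end{proof}

\subsection{Formal subgroups}
The next lemma is the counterpart of the sparsity condition from \cite{BCFN}. For germs of subgroups of $\PGL_2^n$ and odd $p$, such a statement was proved by a different method in \cite{BNS2}.

\begin{lemma}\label{sparse}
Each formal subgroup $\Bb\neq\widehat{G}$ is contained in a subgroup scheme $N\neq G$.
\end{lemma}
\begin{proof}
The normalizer in $G$ of the finite group scheme $\Bb[m]$ is a subgroup scheme containing $\Bb$. Hence we may assume that each $\Bb[m]$ is normal in $G$. Consider the isogenies
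$$G\to G/\Bb[m]\to(G/\Bb[m])^{\mathrm{ad}}.$$
By Fact \ref{isog}, the composite has the kernel $\prod_iG_i[a_i(m)]$ for some integers $a_i(m)$, and the centre of $G/\Bb[m]$ has order at most $r_1\cdots r_n$. Thus $\Bb[m]$ is a subgroup scheme of $\prod_iG_i[a_i(m)]$ of index at most $r_1\cdots r_n$.

Let $U_i$ be a root subgroup of $G_i$. Its image in $G/\Bb[m]$ is unipotent, so it meets the centre trivially. Hence $\Bb[m]\cap U_i=U_i[a_i(m)]$. It follows that $a_i(m)=\min(m,a_i)$ for some $a_i\leqslant\infty$. If some $a_i$ is finite, we take
$$N=G_i[a_i]\times\prod_{j\neq i}G_j.$$
Otherwise, the order of $\Bb[m]$ is at least $p^{m\dim G}/(r_1\cdots r_n)$ for each $m$. This is impossible: we have $\dim\Bb<\dim G$, and the order of $\Bb[m]$ is $O(p^{m\dim\Bb})$ by the Hilbert--Samuel estimate.
\end{proof}

\subsection{The inequality}
Let $\Dd$ be an HS-derivation on a field $L\supseteq E$. We define $\rk_{\Dd}E$ as the height of the ideal of $L\llbracket\mathbf{X}\rrbracket$ generated by the elements $\Dd(x)-x$ for $x\in E$.

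\begin{theorem}\label{abstract}
Assume that the field of absolute constants of $\Dd$ is $C$. If $(h_m)$ is a dense tower over $E$ and the coordinates of each $h_m$ are absolute constants of $\Dd[m]$, then
$$\td(E/C)\geqslant\dim G+\rk_{\Dd}E.$$
\end{theorem}
\begin{proof}
The field $E_m$ is fixed by $\Dd[m]$, so $\bigcap_mE_m=C$. Let $\Bb$ be given by Lemma \ref{subgroup}. If $\Bb\neq\widehat{G}$, then we take $N$ from Lemma \ref{sparse}, and $\kappa_m\in N(R_m)$ for each $m$. This means that the two images of $h_mN$ in $(G/N)(R_m)$ agree. The equalizer of the two maps $E\to R_m$ is $E^{p^m}$, so $h_mN\in(G/N)(E^{p^m})$, contrary to the density. Therefore $\Bb=\widehat{G}$ and $\dim B=\dim G$.

The formula $a\otimes b\mapsto a\,\Dd[m](b)$ defines a ring map from $R_m$ to $L[\mathbf{X}]/(X_1^{p^m},\ldots,X_e^{p^m})$, which sends $\kappa_m$ to $1$. In the limit, we get a local map $R/\nn R\to L\llbracket\mathbf{X}\rrbracket$. The image of the maximal ideal generates the ideal which defines $\rk_{\Dd}E$. Krull's height theorem, applied to the image of a system of parameters, gives $\rk_{\Dd}E\leqslant\dim R/\nn R$. We conclude by Lemma \ref{flat}.
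\end{proof}

\begin{example}\label{canonical}
Let $L$ be the fraction field of $C\llbracket x_1,\ldots,x_e\rrbracket$, with $\Dd(f)=f(\mathbf{x}+\mathbf{X})$. This is the canonical $\widehat{\mathbb{G}}_{\mathrm{a}}^e$-derivation of \cite[Section 3.3]{HK}. Since $\mathbf{x}$ is a $p$-basis, the absolute constants of $\Dd[m]$ are $L^{p^m}$. By unique factorization, $\bigcap_mL^{p^m}=C$. If $E$ contains $x_1,\ldots,x_e$, then $\rk_{\Dd}E=e$.
\end{example}

\section{Ax--Schanuel theorems}\label{secas}
\noindent
We now construct towers out of periods, and we show that they are dense along free subvarieties.

\subsection{The period tower}
We start with $n=1$ and omit the index. Let $H$ be the quotient of the left $\Oo(Y)$-module $\Oo(Y)\{\tau\}\tau$ by the elements $f\phi_a-af$, where $f\in\Oo(Y)\{\tau\}\tau$ and $a\in A$. Parts (1)--(3) below are a form of Gekeler's de Rham theory \cite{Ge1}, and the series in the proof are values of Anderson's generating functions \cite{An}.

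\begin{prop}\label{periods}
The module $H$ is projective of rank $r$. There is a pairing
$$H\times F^r\to\Oo(\Omega),\qquad(\eta,\lambda)\mapsto{\textstyle\int_\lambda}\eta,$$
linear over $\Oo(Y)$ in $\eta$ and over $F$ in $\lambda$, with the following properties.
\begin{enumerate}
\item At each $z\in\Omega$, it induces a perfect pairing between the fibre of $H$ at $\pi(z)$ and $C^r$.
\item For $\gamma\in\Gamma$, we have $(\int_\lambda\eta)(z\gamma)=(\int_{\gamma\lambda}\eta)(z)$.
\item There is $\eta_0\in H$ such that $\int_\lambda\eta_0=\omega(\lambda)$ for all $\lambda$.
\item For each $m\geqslant 1$, the classes of $\tau^k$ with $k\geqslant m$ generate $H$, and the functions $\int_\lambda\tau^k$ are $q^m$-th powers in $\Oo(\Omega)$.
\item If $\Oo(Y)\to K$ is a $C$-algebra map to a field, then the $K^{q^m}$-span of these classes in $H\otimes K$ has dimension at most $r$.
\end{enumerate}
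\end{prop}
\begin{proof}
Choose $t\in A\setminus F^p$. Then $|t|>1$, the extension $\Ff_q(t)\subseteq F$ is separable, and $\phi$ is a Drinfeld $\Ff_q[t]$-module of rank $s=r[F:\Ff_q(t)]$. Let $\exp$ be the exponential of the lattice $\omega(\Lambda)$. For $f\in\Oo(Y)\{\tau\}\tau$ and $\lambda\in\Lambda$, we put
$$\langle f,\lambda\rangle=\sum_{\nu\geqslant 0}t^\nu f\big(\exp(\omega(\lambda)/t^{\nu+1})\big).$$
On each affinoid, we have $\exp(\omega(\lambda)/t^{\nu+1})=O(|t|^{-\nu})$, so the series converges to an element of $\Oo(\Omega)$. The functional equation of $\exp$ and the equality $\exp(\omega(\lambda))=0$ give
$$\langle f\phi_a,\lambda\rangle=\langle f,a\lambda\rangle,\qquad\langle f,t\lambda\rangle=t\langle f,\lambda\rangle,\qquad\langle t-\phi_t,\lambda\rangle=\omega(\lambda),$$
where the last series telescopes.

Let $\widetilde{H}$ be the quotient of $\Oo(Y)\{\tau\}\tau$ by the elements $f\phi_t-tf$. It is free with the basis $\tau,\ldots,\tau^s$. We have obtained a pairing of $\widetilde{H}$ with $\Lambda\otimes_{\Ff_q[t]}C$. Its values are the quasi-periods of the $\Ff_q[t]$-module $\phi$, and the de Rham isomorphism of \cite{Ge1} states that it is perfect at each point. Both sides are modules over $A\otimes_{\Ff_q[t]}C$, and the pairing is balanced. This algebra is a product of copies of $C$. The factor which corresponds to the inclusion $A\subset C$ cuts out the direct summands $H$ and $\Lambda\otimes_AC=C^r$. We define $\int$ by restricting the pairing to these summands. This gives the first assertion and (1). Part (2) follows from the equivariance of $\omega$. For (3) we take $\eta_0=t-\phi_t$, using that $\omega$ is $A$-linear.

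For (4), note that $\tau^k\phi_t-t\tau^k$ is the sum of $(t^{q^k}-t)\tau^k$ and of higher terms, and that $t^{q^k}-t\in C^\times$. So the class of $\tau^k$ lies in the span of the higher classes. Moreover, $\int_\lambda\tau^k$ is a $C$-linear combination of functions of the form
$$\langle\tau^k,\lambda'\rangle=\Big(\sum_{\nu\geqslant 0}t^{\nu/q^k}\exp(\omega(\lambda')/t^{\nu+1})\Big)^{q^k},\qquad\lambda'\in\Lambda,$$
and the inner series converges on affinoids as well.

The span in (5) is the image of the $q^m$-semilinear map $K\{\tau\}\to H\otimes K$, $f\mapsto\tau^mf$. This map kills the elements $f\phi_a-a^{1/q^m}f$. Since $K\{\tau\}$ is a projective $A\otimes_{\Ff_q}K$-module of rank $r$ (it is the motive of $\phi$, see \cite[Section 5.4]{Go}), its quotient by these elements has dimension $r$ over $K$.
\end{proof}
\noindent
We return to an arbitrary $n$. A \emph{frame} on an open subset $Y^0\subseteq Y$ is a choice of a basis $\eta_1,\ldots,\eta_{r_i}$ of the module $H$ of the $i$-th factor over $Y^0$, for each $i$. The matrices $(\int_{\lambda_b}\eta_a)_{a,b}$ define the \emph{period matrix} $\Pi:\pi^{-1}(Y^0)\to G$. The coordinates of the elements $\eta_0$ in the frame define a morphism $\ell:Y^0\to\Pp$. By Proposition \ref{periods}, we have
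\begin{equation}\label{pi}
\Pi(z\gamma)=\Pi(z)\gamma\quad(\gamma\in\Gamma),\qquad z=\ell(\pi(z))\,\Pi(z).
\end{equation}
For $y\in Y^0$ and $g\in G$, we choose $z\in\pi^{-1}(y)$. Let $\delta_{y,g}$ be the local inverse of $\pi$ taking $y$ to $z$, followed by the action of $\Pi(z)^{-1}g$. By \eqref{pi}, this germ of a map from $Y$ to $\Pp$ does not depend on $z$.

\begin{lemma}\label{jets}
For each $\nu$, the $\nu$-jet of $\delta_{y,g}$ at $y$ depends algebraically on $(y,g)\in Y^0\times G$.
\end{lemma}
\begin{proof}
Take $m$ with $p^m>\nu$. By Proposition \ref{periods}(4), Zariski locally on $Y^0$ there is a frame consisting of classes $\tau^k$ with $k\geqslant m$. Its period matrix $\Pi'$ is constant up to order $\nu$ at each point, and $\Pi=(b\circ\pi)\Pi'$ for a morphism $b$ to $G$. By \eqref{pi}, the germ $\delta_{y,g}$ agrees up to order $\nu$ with $y'\mapsto\ell(y')b(y')b(y)^{-1}g$.
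\end{proof}
\noindent
Let $X\subseteq Y$ be an irreducible subvariety and $K=C(X)$. For each $m\geqslant 1$, we choose a frame $\eta^{(m)}$ near the generic point of $X$ which consists of classes $\tau^k$ with $k\geqslant m$. By Proposition \ref{periods}(5), its members in each factor form a basis of the span considered there. Hence the passage from $\eta^{(m)}$ to $\eta^{(m+1)}$ over $K$ is given by some $\beta_m\in G(K^{p^m})$.

Suppose that $W\to\Omega$ is a morphism from a reduced irreducible rigid space, and that the image of $W$ in $Y$ is a Zariski dense subset of $X$. The fraction field $\Mm(W)$ of $\Oo(W)$ contains $K$. Let $\Pi^W_m$ be the pull-back of the period matrix of $\eta^{(m)}$. Then
\begin{equation}\label{tower}
\Pi^W_m\in G\big(\Mm(W)^{p^m}\big),\qquad\Pi^W_{m+1}=\beta_m\Pi^W_m.
\end{equation}
The elements $\beta_m$ do not depend on $W$. We will use this for two different spaces $W$.

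\subsection{Monodromy groups}
If $\phi$ is a Drinfeld $A$-module, let $\phi^{(p^m)}$ be the Drinfeld $A^{p^m}$-module obtained by raising all the coefficients to the power $p^m$. Its torsion points and periods are the $p^m$-th powers of those of $\phi$. We call $X$ \emph{generic} if the following hold over an algebraic closure of $K$.
\begin{enumerate}
\item[(a)] No projection $X\to Y_i$ is constant.
\item[(b)] $\End(\phi_i)=A_i$ for each $i$.
\item[(c)] If $i\neq j$, $m\geqslant 0$ and $F_j=F_i^{p^m}$, then $\phi_j$ is not isogenous to $\phi_i^{(p^m)}$.
\end{enumerate}
Conditions (b) and (c) persist over any field extension of $K$, since homomorphisms of Drinfeld modules are defined over the separable closure.

\begin{lemma}\label{freegeneric}
If $U$ is free, then the Zariski closure $X$ of $\pi(U)$ is generic.
\end{lemma}
\begin{proof}
Condition (a) holds because the fibres of $\Omega_i\to Y_i$ are discrete. Suppose that (b) or (c) fails. The endomorphism or the isogeny in question is defined over a finite extension of $K$, so it specializes to each point of a dense open subset $X^0\subseteq X$. In the case of an endomorphism, its linear coefficient is integral over $A_i$ and not in $A_i$, so it is a constant from $C\setminus F_i$. Passing to lattices, we see that each point of $U\cap\pi^{-1}(X^0)$ lies in an elementary subvariety of type (b) or (c). There are countably many of these, so one of them contains $U$.
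\end{proof}
\noindent
Let $V$ be a smooth connected affine variety with a dominant morphism to $X$, and let $E=C(V)$. We fix a connected component $\widetilde{V}$ of $V^{\mathrm{an}}\times_Y\Omega$ and denote its stabilizer in $\Gamma$ by $\Gamma_V$. We write $\gal(E)$ for the absolute Galois group of $E$.

\begin{lemma}\label{open}
The image of $\gal(E)$ acting on the ad\`elic Tate modules of $\phi_1,\ldots,\phi_n$ is the closure of $\Gamma_V$ in $\prod_i\SL_{r_i}(\Aa_i)$. If $X$ is generic, then this image projects onto an open subgroup of each factor.
\end{lemma}
\begin{proof}
We argue as in \cite[Lemma 2.1]{BP}. Let $\Gamma'\subseteq\Gamma$ be a product of principal congruence subgroups. Then $\Omega/\Gamma'\to Y$ is the finite \'etale cover given by the corresponding torsion points. The image of $\widetilde{V}$ is a connected component of the pull-back of this cover to $V$, and its stabilizer is the image of $\Gamma_V$ in $\Gamma/\Gamma'$. Analytic and algebraic components coincide, so $\gal(E)$ and $\Gamma_V$ have the same image in $\Gamma/\Gamma'$. This proves the first assertion.

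By \cite[Thms. 1.1 and 2.3]{BP}, the geometric monodromy group of a smooth irreducible subvariety of $Y_i$ of positive dimension, whose generic endomorphism ring is $A_i$, is open in $\SL_{r_i}(\Aa_i)$. We apply this to a dense open subset $X_i$ of the closure of the image of $X$. Since $E$ is finitely generated over $C(X_i)$, the map $\gal(E)\to\gal(C(X_i))$ has open image.
\end{proof}
\noindent
We need three known results on Galois representations.

\begin{fact}\label{arith}
Let $\pp$ be a prime of $A$, and let $\mathcal{X}$ be a normal integral scheme, dominant and of finite type over $\spec A\setminus\{\pp\}$. Let $\psi_1,\psi_2$ be Drinfeld $A$-modules over $\mathcal{X}$, and let $T_1,T_2$ be the rational $\pp$-adic Tate modules of their generic fibres.
\begin{enumerate}
\item \textup{(\cite{Ge2}, \cite[Section 4.12]{Go})} Let $x$ be a closed point of $\mathcal{X}$ above a prime $\qq$. The characteristic polynomial of the Frobenius element of $x$ on $T_i$ has coefficients in $A$, and its constant term generates $\qq^{[k(x):A/\qq]}$. If $\psi_i$ is ordinary at $x$, then at each place above $\qq$ all the roots except one are units.
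\item \textup{(\cite{Tag}, \cite{Tam})} If $T_1\cong T_2$ over a finite extension of the function field of $\mathcal{X}$, then the generic fibres are isogenous over this extension.
\item \textup{(\cite[Thm. 0.3]{Pi})} If the geometric generic fibre of $\psi_1$ has the endomorphism ring $A$, then the closed points where $\psi_1$ is ordinary have positive Dirichlet density.
\end{enumerate}
\end{fact}

\begin{lemma}\label{tate}
Let $\psi_1,\psi_2$ be Drinfeld $A$-modules of rank $r$ and generic characteristic over a finitely generated extension $E$ of $C$. Assume that the geometric endomorphism ring of $\psi_1$ is $A$, and that its rational $\pp$-adic Tate module $T_1$ is absolutely irreducible under $\gal(E)$.
\begin{enumerate}
\item If $T_2\cong T_1$, then $\psi_1$ and $\psi_2$ are isogenous over a finite extension of $E$.
\item If $r\geqslant 3$, then $T_2$ is not isomorphic to the dual $T_1^\vee$.
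\end{enumerate}
\end{lemma}
\begin{proof}
Choose a finitely generated field $C_0$ with $F\subseteq C_0\subset C$ and a geometrically integral $C_0$-variety $V_0$, such that $E=C(V_0)$ and both modules are defined over $E_0=C_0(V_0)$. The image of $\gal(E)$ in $\gal(E_0)$ is the kernel of the map to $\gal(C_0)$, so it is normal. Suppose that $T_2\cong T$ under $\gal(E)$, where $T$ is $T_1$ or $T_1^\vee$. By Schur's lemma, the $\gal(E)$-maps $T\to T_2$ form a line, on which $\gal(E_0)$ acts by a character $\chi$. Thus $T_2\cong T\otimes\chi$ under $\gal(E_0)$. We spread both modules out over a scheme $\mathcal{X}$ as in Fact \ref{arith}, with the function field $E_0$.

If $T=T_1$, then $\chi^r=\det T_2/\det T_1$. By Fact \ref{arith}(1), this character takes values in $A^\times=\Ff_q^\times$ on the Frobenius elements. By the Chebotarev density theorem, $\chi$ has finite order, and Fact \ref{arith}(2) gives (1).

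If $T=T_1^\vee$, then $\chi^r=\det T_1\det T_2$. We evaluate at the Frobenius element of a point $x$ where $\psi_1$ is ordinary, which exists by Fact \ref{arith}(3). Let $v$ be a valuation of $F^{\mathrm{alg}}$ above $\qq$, normalized so that both determinants have valuation $1$. Then $v(\chi)=2/r$, and some eigenvalue $\alpha$ on $T_1$ has $v(\alpha)=1$. The element $\chi/\alpha$ is an eigenvalue on $T_2$, so it is integral. Hence $2/r\geqslant 1$, which proves (2).
\end{proof}

\begin{prop}\label{monodromy}
If $X$ is generic, then the image of $\Gamma_V$ in $G$ is Zariski dense.
\end{prop}
\begin{proof}
Let $G'$ be the Zariski closure of this image. An open subgroup of $\SL_{r_i}$ over a completion of $F_i$ is Zariski dense. So, by Lemma \ref{open}, $G'$ projects onto each $G_i$.

It is enough to show that $G'$ projects onto each $G_i\times G_j$. Indeed, the kernel of $G'(C)\to G_j(C)$ then maps onto $G_i(C)$ for each $j\neq i$. The iterated commutator of these kernels lies in $G_i(C)$, and it is equal to $G_i(C)$ because this group is perfect.

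Thus we may assume that $n=2$ and $G'\neq G$. The groups $G_i(C)$ are simple, so by Goursat's lemma both projections of $G'$ are bijective. Hence $G'$ is connected and semisimple, and the projections are isogenies, which factor through the adjoint group of $G'$. By Fact \ref{isog}, we have $r_1=r_2=r$. Moreover, after possibly exchanging the factors, there are $m\geqslant 0$ and $u\in\GL_r(C)$ such that
\begin{equation}\label{graph}
\gamma_2=u\big(\gamma_1^{(p^m)}\big)^\dagger u^{-1}
\end{equation}
up to a scalar, for all $(\gamma_1,\gamma_2)\in\Gamma_V$. Both sides have determinant $1$, so the scalar is a character of $\Gamma_V$ with values in the $r$-th roots of unity. Let $\Delta$ be its kernel and $\Delta_1,\Delta_2$ be the projections of $\Delta$. The closure of $\Delta_i$ in $\SL_r(\Aa_i)$ is still open.

\smallskip\noindent
{\bf Claim.} The field $F_i$ is generated by the traces of the elements of $\Delta_i$.

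\smallskip\noindent
\emph{Proof of the Claim.}
For all $x,y$ in a neighbourhood of $0$ in $\Aa_i$, the closure of $\Delta_i$ contains the direct sum of $\left(\begin{smallmatrix}1+xy&x\\y&1\end{smallmatrix}\right)$ and an identity matrix. Its trace is $r+xy$. Taking for $x$ a fixed non-zero element of $A_i$, we see that the closure in $\Aa_i$ of the trace field $F_0$ has non-empty interior. In particular, $F_0$ is infinite, so $[F_i:F_0]$ is finite. Take a place $v$ of $F_0$ which is not below $\infty$. Then $F_{0,v}$ has non-empty interior in $F_i\otimes_{F_0}F_{0,v}=\prod_{w|v}F_{i,w}$, which forces $F_0=F_i$. The Claim is proved.

\smallskip
Since $\Delta_1$ is closed under inverses, \eqref{graph} gives $\tr(\Delta_2)=\tr(\Delta_1)^{p^m}$. By the Claim, $F_2=F_1^{p^m}$, and so $A_2=A_1^{p^m}$. Thus $\psi_1=\phi_1^{(p^m)}$ and $\psi_2=\phi_2$ are Drinfeld modules over the same ring. After multiplying by $u$, the equations \eqref{graph} for $\Delta$ become linear equations in $u$ over $F_2$, so they have a non-zero solution over $F_2$. It is invertible, because $\Delta_1$ is absolutely irreducible.

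By continuity, \eqref{graph} holds on the closure of $\Delta$. By Lemma \ref{open}, this closure is the image of $\gal(E')$ for a finite separable extension $E'$ of $E$. Over $E'$, the module $T_1$ is absolutely irreducible, and either $T_2\cong T_1$, or $r\geqslant 3$ and $T_2\cong T_1^\vee$. By Lemma \ref{tate}, the modules $\psi_1$ and $\psi_2$ are isogenous, which contradicts (c).
\end{proof}

\begin{cor}\label{dense}
Assume that $X$ is generic and $E$ is a finitely generated extension of $K$. Then any sequence $(h_m)$ in $G(E)$ satisfying $h_{m+1}=\beta_mh_m$ is a dense tower.
\end{cor}
\begin{proof}
It is a tower, since $\beta_m\in G(K^{p^m})$. Suppose that $y_m=h_mN$ lies in $(G/N)(E^{p^m})$ for each $m$. Choose $V$ as above with $C(V)=E$. The space $\widetilde{V}$ is smooth and connected, so the field $\Mm=\Mm(\widetilde{V})$ is defined, and it contains $E$. We write $\Pi_m$ for $\Pi^{\widetilde{V}}_m$.

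By \eqref{tower}, the point $y_0=\Pi_m^{-1}y_m$ does not depend on $m$, and it lies in $(G/N)(\Mm^{p^m})$ for all $m$. The field $\Mm$ embeds into a field as in Example \ref{canonical}, so $y_0\in(G/N)(C)$. An element $\gamma\in\Gamma_V$ acts on $\Mm$, fixing $E$ and taking $\Pi_1$ to $\Pi_1\gamma$. Applying it to the equality $y_1=\Pi_1y_0$, we get $\gamma y_0=y_0$. By Proposition \ref{monodromy}, the whole group $G(C)$ fixes $y_0$. Hence the homogeneous variety $G/N$ is a point, and $N=G$.
\end{proof}

\subsection{The main theorem}
We use the affine coordinates on $\Omega$ obtained by making the last homogeneous coordinate of each $z_i$ equal to $1$. For $f\in\Oo(Y)$, let $D_{\mathbf{i}}f\in\Oo(\Omega)$ be the Taylor coefficients of $f\circ\pi$ in these coordinates. For an analytic subvariety $U$, we define $\td_U(z,\pi)$ as the transcendence degree over $C$ of the restrictions to $U$ of the coordinates and of the functions $f\circ\pi$. It is the dimension of the Zariski closure of the graph of $\pi|_U$ in $\Pp\times Y$. Adding the functions $D_{\mathbf{i}}f$ with $|\mathbf{i}|\leqslant 2$, we get $\td_U(z,\pi,D\pi,D^2\pi)$.

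\begin{theorem}\label{main}
If $U$ is a free analytic subvariety of $\Omega$, then the following hold.
\begin{enumerate}
\item $\td_U(z,\pi)\geqslant\dim U+\dim Y$.
\item $\td_U(z,\pi,D\pi,D^2\pi)\geqslant\dim U+\dim G$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $X$ be the Zariski closure of $\pi(U)$, which is generic by Lemma \ref{freegeneric}, and let $e=\dim U$. At a smooth point of $U$, we choose local parameters $x_1,\ldots,x_e$ among the affine coordinates translated by constants. This embeds $\Mm(U)$ into the HS-field $L$ from Example \ref{canonical}. We put
$$h_m=\Pi^U_m,\qquad E=K(h_1)\subseteq L.$$
By \eqref{tower}, all the $h_m$ lie in $G(E)$ and $h_m\in G(L^{p^m})$. By Corollary \ref{dense}, they form a dense tower. Let $\xi\in Y(K)$ and $\zeta\in\Pp(L)$ be the points given by $\pi|_U$ and $z|_U$. By \eqref{pi} for the frame $\eta^{(1)}$, we have $\zeta=\ell(\xi)h_1$. In particular, $x_1,\ldots,x_e\in E$. Theorem \ref{abstract} gives
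$$\td(E/C)\geqslant\dim G+e.$$
The point $h_1$ lies on the variety $\{g\in G\mid\ell(\xi)g=\zeta\}$. This variety is defined over $K(\zeta)$ and its dimension is $\dim G-\dim Y$, which proves (1).

For (2), let $E'\supseteq K(\zeta)$ be the field generated by the functions listed there. It suffices to show that $h_1$ is algebraic over $E'$. The $2$-jet of $\pi$ along $U$ is an isomorphism, defined over $E'$, from the second order neighbourhood of $\zeta$ in $\Pp_L$ to that of $\xi$ in $Y_L$. The local inverse of $\pi$ at a point $z$ is $\delta_{\pi(z),\Pi(z)}$. Hence, by Lemma \ref{jets}, the inverse of our isomorphism is $J\cdot h_1$, where $J$ is the $2$-jet of $\delta_{\xi,1}$, which is defined over $K$.

Let $\sigma$ be an automorphism of $L^{\mathrm{alg}}$ over $E'$. Then $J\cdot h_1=J\cdot\sigma(h_1)$, so $h_1^{-1}\sigma(h_1)$ is the identity on the second order neighbourhood of $\zeta$. In affine coordinates centred at a fixed point, a projective transformation has the form $x\mapsto xa/(1+xb)$, and it is the identity up to order $2$ only if $a=1$ and $b=0$. Therefore $\sigma(h_1)=h_1$ for all $\sigma$, and $h_1$ is algebraic over $E'$.
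\end{proof}

\begin{remark}
The assumption on the level is harmless. Suppose that each $\Gamma_i$ is normal of finite index in a group $\Gamma_i^+\subset\GL_{r_i}(F_i)$, and let $Y^+=\Omega/\prod_i\Gamma_i^+$. The map $Y\to Y^+$ is finite. It is \'etale at $\pi(z)$ whenever $z$ is in no elementary subvariety of type (b), since the stabilizer of such $z$ consists of scalars. A free $U$ contains such points, so passing to $Y^+$ does not change either transcendence degree. For example, for the Drinfeld $j$-function of $\Ff_q[T]$ and a free $U$, we get
$$\td_U\big(z_i,\ j(z_i),\ D_1j(z_i),\ D_2j(z_i)\ \big|\ i\leqslant n\big)\geqslant\dim U+3n.$$
For odd $q$ this is the main result of \cite{BNS2}, and for even $q$ it confirms the expectation stated there.
\end{remark}

\begin{cor}\label{relative}
Let $U$ be any analytic subvariety of $\Omega$. There is a weakly special $S\subseteq\Omega$ containing $U$ such that
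$$\td_U(z,\pi)\geqslant\dim U+\dim S.$$
If the Zariski closure of $U$ in $\Pp$ has dimension $\dim U$, then $\pi(U)$ is Zariski dense in $\pi(S)$ \textup{(}the Ax--Lindemann theorem\textup{)}.
\end{cor}
\begin{proof}
We use induction on $\dim\Omega$, the case of a point being trivial. If $U$ is free, we take $S=\Omega$. Otherwise, $U=\iota(U')$ for an embedding $\iota:\Omega'\to\Omega$ from Section \ref{secspecial}. Since $\Pp'\times Y'\to\Pp\times Y$ is finite, the transcendence degrees for $U$ and $U'$ agree, and we apply the induction hypothesis. Under the last assumption, the inequality shows that the Zariski closure of $\pi(U)$ has dimension at least $\dim S$. It is contained in the irreducible variety $\pi(S)$, so they are equal.
\end{proof}

\section{Atypical intersections}\label{seczp}
\noindent
Let $X\subseteq Y$ be a closed irreducible subvariety. An irreducible subvariety $Z\subseteq X$ is \emph{atypical} if there is a special subvariety $S\subseteq Y$ containing $Z$ such that
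$$\dim Z>\dim X+\dim S-\dim Y.$$
The Zilber--Pink conjecture in this setting predicts that all the atypical subvarieties of $X$ lie in a finite union of proper special subvarieties. Its geometric part concerns those $Z$ which have no constant projection to a factor $Y_i$. In characteristic $0$, the geometric part was deduced from the Ax--Schanuel theorem in \cite{DR} and \cite{BKU}. Our argument uses constructibility in the way it is used in \cite{BU}, and the closedness of the conditions on leaves as in \cite{BNS2}.

\subsection{Uniformity}
Degrees in $\Pp$ are taken with respect to the Segre embedding.

\begin{theorem}\label{uniform}
For each $D\geqslant 1$, there is a finite union $\Sigma$ of proper special subvarieties of $Y$ with the following property. Let $Q\subseteq\Pp$ be an irreducible subvariety of degree at most $D$, and let $U\subseteq Q\cap\pi^{-1}(X)$ be an analytic subvariety on which no $z_i$ is constant. If
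$$\dim U>\dim X+\dim Q-\dim Y,$$
then $\pi(U)\subseteq\Sigma$.
\end{theorem}
\begin{proof}
We may fix $k=\dim Q$. Finitely many open sets with frames cover $Y$, so we may also fix one of them, $Y^0$, and consider only those $U$ which meet $\pi^{-1}(Y^0)$. Each $Q$ is cut out, as a set, by forms of degree $D$. Hence the varieties $Q$ are among the supports of the fibres $Q_t$ of a closed subscheme of $\Pp\times P$, where $P$ is of finite type and all the fibres have dimension at most $k$.

For $s=(y,g,t)\in(X\cap Y^0)\times G\times P$, let $\mathcal{I}_s$ be the intersection of the formal completion of $X$ at $y$ with $\delta_{y,g}^{-1}(Q_t)$. It may be empty. Let $\mathcal{I}_{s,i}$ be its intersection with the fibre of $Y\to Y_i$ through $y$. For $z\in\pi^{-1}(y)$, the map $\pi$ identifies $\mathcal{I}_s$ with the completion at $z$ of
\begin{equation}\label{inter}
\pi^{-1}(X)\cap Q_t\,g^{-1}\Pi(z),
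\end{equation}
and it identifies $\mathcal{I}_{s,i}$ with the part where the $i$-th coordinate is equal to $z_i$.

We claim that the conditions $\dim\mathcal{I}_s\geqslant e$ and $\dim\mathcal{I}_{s,i}\geqslant e$ are Zariski closed in $s$. A Noetherian local $C$-algebra with the residue field $C$ has dimension at least $e$ if and only if, for each $\nu$, its quotient by the $(\nu+1)$-st power of the maximal ideal has length at least $\binom{\nu+e}{e}$. (Use Noether normalization for the associated graded ring.) By Lemma \ref{jets}, for a fixed $\nu$ these quotients give the fibres of a finite scheme over the space of parameters $s$. So their length is upper semicontinuous, and the claim follows. Therefore the set
$$Z_e=\{s\mid\dim\mathcal{I}_s\geqslant e\ \text{ and }\ \dim\mathcal{I}_{s,i}<e\text{ for all }i\}$$
is constructible. Let $X^*\subseteq X$ be the union of the projections of the sets $Z_e$, for $1\leqslant e\leqslant\dim X$ with $e>\dim X+k-\dim Y$. It is constructible as well.

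Take $y\in X^*$, coming from $s\in Z_e$, and $z\in\pi^{-1}(y)$. The space \eqref{inter} has an irreducible component $U'$ through $z$ of dimension at least $e$. No $z_i$ is constant on $U'$, since $\dim\mathcal{I}_{s,i}<e$. We have
$$\td_{U'}(z,\pi)\leqslant k+\dim X<\dim U'+\dim Y.$$
By Theorem \ref{main}(1), $U'$ lies in an elementary subvariety, which must be of type (b) or (c). Thus $X^*$ is covered by countably many proper special subvarieties. Since $X^*$ is constructible and $C$ is uncountable, finitely many of them cover $X^*$. Let $\Sigma$ be their union.

Let now $U$ and $Q=Q_t$ be as in the statement. We may enlarge $U$ to an irreducible component of $Q\cap\pi^{-1}(X)$. If $z\in U\cap\pi^{-1}(Y^0)$ is on no other component, then $(\pi(z),\Pi(z),t)\in Z_{\dim U}$, so $\pi(z)\in\Sigma$. Such points are dense in $U$, hence $\pi(U)\subseteq\Sigma$.
\end{proof}

\subsection{The Zilber--Pink conjecture}
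\begin{theorem}\label{geozp}
There is a finite union of proper special subvarieties of $Y$ which contains each atypical subvariety of $X$ having no constant projection to a factor $Y_i$. In particular, for $n=1$ it contains all the atypical subvarieties of positive dimension.
\end{theorem}
\begin{proof}
We apply Theorem \ref{uniform} with the bound $D$ from Remark \ref{degree}. Let $Z$ be such an atypical subvariety, witnessed by $S=\pi(\iota(\Omega'))$. The map $Y'\to S$ is finite and onto, so some subvariety $Z'\subseteq Y'$ of dimension $\dim Z$ dominates $Z$. Let $U$ be the image under $\iota$ of an irreducible component of the preimage of $Z'$ in $\Omega'$. Then $\dim U=\dim Z$ and $\pi(U)$ is Zariski dense in $Z$, so no $z_i$ is constant on $U$. We take $Q=\iota(\Pp')$, which has dimension $\dim S$, and we get $Z\subseteq\Sigma$.
\end{proof}
\noindent
For curves with a transcendental field of definition, the geometric part gives the whole conjecture. We spread the curve out to a surface, as is done in characteristic $0$ (see \cite{BD}).

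\begin{theorem}\label{curves}
Let $Y$ be a Drinfeld modular variety of rank $r\geqslant 3$. Let $X\subset Y$ be an irreducible curve which is not defined over $F^{\mathrm{alg}}$ and lies in no proper special subvariety. Then only finitely many points of $X$ correspond to Drinfeld modules whose endomorphism ring is larger than $A$.
\end{theorem}
\begin{proof}
The points in question are those which lie on a proper special subvariety $S$. The codimension of $S$ is $r-r'$ for a proper divisor $r'$ of $r$, so it is at least $2$.

The field of definition of $X$ over $F^{\mathrm{alg}}$ has finite positive transcendence degree. Hence there is an algebraically closed field $C_0$, with $F^{\mathrm{alg}}\subseteq C_0\subset C$, such that $X$ is not defined over $C_0$ but is defined over an extension of $C_0$ of transcendence degree $1$. The smallest $C_0$-subvariety $X_0\subseteq Y$ containing $X$ is irreducible of dimension at most $2$. Let $\Sigma$ be given by Theorem \ref{geozp} for $X_0$.

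The curve $X$ has finitely many points in $Y(C_0)$, since otherwise it would be defined over $C_0$. Let $x\in X\cap S$ be any other point, and let $Z$ be its locus over $C_0$. As $S$ is defined over $C_0$, we have $Z\subseteq X_0\cap S$, and
$$\dim Z\geqslant 1>\dim X_0+\dim S-\dim Y.$$
Therefore $x\in\Sigma$. The set $X\cap\Sigma$ is finite by the assumption on $X$.
\end{proof}

\section{Isolated points and other uniformizations}\label{secfur}
\noindent
Theorem \ref{geozp} says nothing about the isolated atypical points of a subvariety defined over $F^{\mathrm{alg}}$. In characteristic $0$, such points are approached by combining the Ax--Schanuel theorem with point counting and with bounds for heights and Galois orbits \cite{DR}. Rigid analytic point counting has been applied to Drinfeld modular curves in \cite{BNS1}, and Theorem \ref{main} supplies the transcendence input in all ranks. We have not proved the arithmetic bounds.

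Lemmas \ref{flat} and \ref{subgroup} hold for any affine algebraic group $G$, with the same proofs. Lemma \ref{sparse} does not: $\mathbb{G}_{\mathrm{a}}^2$ has Zariski dense formal subgroups of dimension one (see \cite{BNS2}). For this reason our argument does not cover the universal Drinfeld module over $Y$, where the group has a unipotent radical. We expect that the recursion behind Proposition \ref{periods} gives towers for other uniformizable families of Anderson modules. For these, one would also need a substitute for the theorem of Breuer and Pink.

\end{document}
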